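\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cQ}{\mathcal Q_0}
\newcommand{\cN}{\mathcal N}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cH}{\mathcal H}
\newcommand{\ep}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\wk}{\rightharpoonup}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{From the Q-tensor flow with general elastic constants\\ to the Oseen--Frank flow}
\author{Claude}
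\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the relaxed Q-tensor flow in $\R^3$ for an arbitrary uniformly elliptic quadratic elastic energy. As the relaxation parameter tends to zero, a subsequence of solutions converges for all time to a weak solution of the corresponding director flow. The limit is smooth outside a closed set of finite three-dimensional parabolic Hausdorff measure. This removes the one-constant assumption from a theorem of Wang, Wang and Zhang. It also gives global, partially regular weak solutions of the three-dimensional Oseen--Frank flow for all positive Frank constants. The main step is a small-energy estimate for non-minimizing solutions that uses no monotonicity formula.
\end{abstract}

\section{Introduction}

A nematic liquid crystal can be described by a unit director $n$, as in the Oseen--Frank theory, or by a symmetric traceless tensor $Q$, as in the Landau--de Gennes theory. The first description should follow from the second when the bulk energy dominates. In real materials the elastic constants are unequal. The monotonicity formula, the Bochner inequality and the maximum principle of harmonic map theory are then unavailable.

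In the static case, Majumdar--Zarnescu \cite{MZ} justified the limit for minimizers with one elastic constant, and Contreras--Lamy \cite{CL} treated minimizers of anisotropic energies. Partial regularity of Oseen--Frank minimizers is due to Hardt--Kinderlehrer--Lin \cite{HKL}, and full boundary regularity was recently obtained by Dai--Fu--Wang--Wang \cite{DFWW}. These anisotropic results depend on minimality. For critical points, Feng--Hong \cite{FH} identified the limit equation assuming strong convergence, and asked whether an energy bound suffices.

In the dynamic case with unequal constants, Hong--Xin \cite{HX} constructed global weak solutions of the director flow in two dimensions. In three dimensions, convergence of relaxed models is known before the first singular time, even with a fluid \cite{WZZ,HLX,FHM}. Wang--Wang--Zhang \cite{WWZ} proved convergence for all time, and partial regularity of the limit, for the Q-tensor flow with $L_2=L_3=L_4=0$. They follow Struwe \cite{St} and Chen--Struwe \cite{CS}, and use all three tools named above.

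Here we prove the theorem of \cite{WWZ} for general elastic energies, with no restriction on the size of the anisotropy or of the data. To our knowledge, even the global existence of weak solutions of the limit flow was open in three dimensions.

\subsection{The relaxed Q-tensor flow with general elastic energy}

Let $\cQ$ be the space of symmetric traceless $3\times3$ matrices. A dot denotes any Euclidean inner product. For $a,b,c>0$ put
\[
f_B(Q)=-\frac a2|Q|^2-\frac b3\tr Q^3+\frac c4|Q|^4,\qquad F=f_B-\min_{\cQ}f_B,
\]
and let $\cJ$ be the gradient of $F$ in $\cQ$. The zero set of $F$ is (see \cite{MZ})
\[
\cN=\Big\{s_+\Big(n\otimes n-\frac13I\Big):n\in S^2\Big\},\qquad s_+=\frac{b+\sqrt{b^2+24ac}}{4c}.
\]
We allow any elastic density of the form
\begin{equation}\label{H}
W(Q,p)=\tfrac12A(Q)[p,p],\qquad A(Q)[p,p]\ge\lambda|p|^2\qquad(Q\in\cQ,\ p\in\cQ^3),
\end{equation}
where $\lambda>0$, the symmetric bilinear form $A(Q)$ is smooth in $Q$, and $A$, $DA$, $D^2A$ are bounded. The usual Landau--de Gennes density is
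\[
f_E(Q,\na Q)=\tfrac12\big(L_1|\na Q|^2+L_2Q_{ij,j}Q_{ik,k}+L_3Q_{ij,k}Q_{ik,j}+L_4Q_{ij}Q_{kl,i}Q_{kl,j}\big).
\]
Assumption \eqref{H} covers the following cases.

\smallskip\noindent
(E1) \emph{$L_4=0$, $L_1>0$ and $3L_1+2(L_2+L_3)>0$.} This is the whole range in which the flow with $L_4=0$ is strictly parabolic, since its symbol is the form $L_1|\xi|^2|Q|^2+(L_2+L_3)|Q\xi|^2$. The density $f_E$ is positive definite if $-L_1<L_3<2L_1$ and $6L_1+10L_2+L_3>0$ (see \cite{CL}, where $L_2$ and $L_3$ are interchanged). The flow depends only on $L_1$ and $L_2+L_3$, so we can meet these conditions by taking $L_3$ slightly larger than $-L_1$.

\smallskip\noindent
(E2) \emph{$L_4\ne0$ and $f_E(Q,\cdot)$ is positive definite for $Q\in\cN$.} The cubic term has to be modified away from $\cN$, since otherwise the energy is unbounded below \cite{BM}. As $f_E$ is affine in $Q$ and $0$ is the barycentre of $\cN$, the form $f_E(0,\cdot)$ is positive definite. We take $W=\chi(Q)f_E(Q,p)+(1-\chi(Q))f_E(0,p)$. Here $\chi$ is a cutoff equal to $1$ near $\cN$ and supported where $f_E(Q,\cdot)$ is positive definite.

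\smallskip\noindent
(E3) \emph{Arbitrary Frank constants $k_1,k_2,k_3>0$.} Let $\alpha=\min k_i$ and $P=Q/s_++I/3$, and let $\chi$ be a cutoff equal to $1$ near $\cN$. In the spirit of \cite{HKL,GNS}, set
\[
2W=\tfrac\alpha2|\na P|^2+\chi(Q)\big[(k_1-\alpha)|P\dv P|^2+(k_2-\alpha)(\varepsilon_{ijk}P_{il}\pa_jP_{kl})^2+(k_3-\alpha)|(I-P)\dv P|^2\big].
\]
For $P=n\otimes n$ the three squares in brackets are $(\dv n)^2$, $(n\cdot\curl n)^2$ and $|n\times\curl n|^2$. Hence $W$ equals
\[
W_{OF}=\tfrac12\big(k_1(\dv n)^2+k_2(n\cdot\curl n)^2+k_3|n\times\curl n|^2\big)
\]
plus the null Lagrangian $\frac\alpha2\big(\tr((\na n)^2)-(\dv n)^2\big)$.

\smallskip
For $0<\ep\le1$ let $E_\ep(Q)=\int_{\R^3}\big(W(Q,\na Q)+\ep^{-2}F(Q)\big)dx$. The relaxed flow is
\begin{equation}\label{flow}
\pa_tQ_\ep=\dv W_p(Q_\ep,\na Q_\ep)-W_Q(Q_\ep,\na Q_\ep)-\ep^{-2}\cJ(Q_\ep),\qquad Q_\ep(0)=Q_{\ep,0},
\end{equation}
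with $E_\ep(Q_{\ep,0})<\infty$. Our $\ep^2$ is the $\ep$ of \cite{WWZ}, and their constant $\Gamma$ is absorbed into the time variable.

When $A$ depends on $Q$ the system is quasilinear, and we construct solutions by minimizing movements \cite{AGS}. Given $h>0$, put $u^0=Q_{\ep,0}$ and let $u^j$ be a minimizer of
\begin{equation}\label{scheme}
u\mapsto E_\ep(u)+\frac1{2h}\int_{\R^3}|u-u^{j-1}|^2.
\end{equation}
Minimizers exist by the direct method. The \emph{discrete flow} is given by $u(0)=u^0$ and
\[
u(t)=u^j,\qquad g(t)=g^j=(u^j-u^{j-1})/h\qquad\text{for }(j-1)h<t\le jh.
\]
A \emph{variational solution} of \eqref{flow} is a limit of discrete flows along a sequence $h\to0$, in $L^2_{loc}(\R^3)$ locally uniformly in $t\ge0$.

\begin{Proposition}\label{prop:exist}
Variational solutions exist. Each has $\sup_tE_\ep(Q_\ep(t))<\infty$ and $\pa_tQ_\ep\in L^2(\R^3\times\R_+)$, and solves \eqref{flow} in distributions. If $A$ is constant, as in {\rm(E1)}, there is only one solution with these properties, and it is a strong solution.
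\end{Proposition}

\subsection{Main result}

Write $\R_+=(0,\infty)$ and $[\Omega,Q]=\Omega Q-Q\Omega$. For $Q\in\cN$ we have $T_Q\cN=\{[\Omega,Q]:\Omega\in so(3)\}$. The limit flow is
\begin{equation}\label{limit}
\pa_tQ-\dv W_p(Q,\na Q)+W_Q(Q,\na Q)\perp T_Q\cN.
\end{equation}

\begin{Definition}
A map $Q:\R^3\times\R_+\to\cN$ with $\na Q\in L^\infty_tL^2_x$ and $\pa_tQ\in L^2_{t,x}$ is a weak solution of \eqref{limit} if
\begin{equation}\label{weak}
\iint\pa_tQ\cdot\xi+W_p(Q,\na Q)\cdot\na\xi+W_Q(Q,\na Q)\cdot\xi=0
\end{equation}
for every bounded, compactly supported $\xi\in L^2_tH^1_x$ with $\xi\in T_Q\cN$ a.e.
\end{Definition}

Let $\widehat W(n,\na n)$ be the value of $W$ on the field $s_+(n\otimes n-|n|^2I/3)$. Let $\mathcal P^3$ be the three-dimensional Hausdorff measure for the parabolic metric.

\begin{Theorem}\label{thm:main}
Let $W$ satisfy \eqref{H} and let $\ep_k\to0$. Let $Q_k$ be variational solutions of \eqref{flow} with $\ep=\ep_k$, whose initial data satisfy $E_{\ep_k}(Q_{k,0})\le E_0$ and $Q_{k,0}\to Q_0$ in $L^2_{loc}$. Along a subsequence the following hold.
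\begin{enumerate}
\item $Q_k(t)\wk Q(t)$ in $H^1_{loc}(\R^3)$ for every $t\ge0$, where $Q$ is a weak solution of \eqref{limit} with $Q(0)=Q_0$.
\item $Q=s_+(n\otimes n-\frac13I)$, where $n$ is an $S^2$-valued weak solution of
\begin{equation}\label{director}
2s_+^2\,\pa_tn=(I-n\otimes n)\big(\dv\widehat W_p(n,\na n)-\widehat W_n(n,\na n)\big).
\end{equation}
Its initial value can be either of the two $H^1_{loc}$ liftings of $Q_0$.
\item There is a relatively closed set $\Sigma\subset\R^3\times\R_+$ outside which $n$ is smooth, $\na Q_k\to\na Q$ in $L^2_{loc}$, and $\ep_k^{-2}F(Q_k)\to0$ in $L^1_{loc}$. With $\Sigma_t=\{x:(x,t)\in\Sigma\}$ and $C=C(W,F)$,
\[
\mathcal P^3(\Sigma)\le CE_0^3,\qquad\cH^1(\Sigma_t)\le CE_0\ \text{ for every }t>0,\qquad\Sigma_t=\emptyset\ \text{ for }t>CE_0^2.
\]
\end{enumerate}
\end{Theorem}

\begin{Corollary}\label{cor}
Let $k_1,k_2,k_3>0$, and let $n_0:\R^3\to S^2$ have $\na n_0\in L^2$. The gradient flow of $\int W_{OF}$ has a global weak solution with initial value $n_0$, which is smooth outside a relatively closed subset of $\R^3\times\R_+$ of finite $\mathcal P^3$ measure.
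\end{Corollary}

\begin{Remark}
For $W=\frac{L_1}2|\na Q|^2$, equation \eqref{director} is $\pa_tn=L_1(\Delta n+|\na n|^2n)$, and we recover the main theorem of \cite{WWZ}. We do not claim uniqueness of the limit, and we do not treat the coupling with a fluid.
\end{Remark}

\begin{Remark}
The new ingredient is Proposition \ref{prop:key}. If it failed, we could blow up at the ball where the scaled energy around a concentration point is least. The limiting concentration set carries a divergence-free stress with positive trace, so it has to leave any bounded region that it meets through at least two points. The choice of the ball, however, produces a half-space with too little energy for two strands.

The other ingredients are adapted from known methods. Defect measures and their stress come from Lin \cite{Lin}, and the use of good time slices from Lin--Wang \cite{LW}. Lemma \ref{lem:small} is the classical blow-up argument for minimizers \cite{Gi,HKL}. A stress measure also replaces monotonicity in \cite{DFWW}, by a different argument for minimizers at the boundary.
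\end{Remark}

\section{Technical lemmas and interior regularity estimates}

Unless stated otherwise, constants depend only on $W$ and $F$. We write $d(Q)=\dist(Q,\cN)$.

\begin{Lemma}\label{lem:F}
There is $d_0>0$ such that
\begin{enumerate}
\item[(i)] $C^{-1}d^2\le F\le C(d^2+d^4)$, $|\cJ|\le C(d+d^3)$ and $-C\le D^2F\le C(1+|Q|^2)$ on $\cQ$;
\item[(ii)] $d\le C|\cJ|$ and $D^2F\ge-Cd$ where $d\le d_0$;
\item[(iii)] $\cJ(Q)\cdot[\Omega,Q]=0$ for all $Q\in\cQ$ and $\Omega\in so(3)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Near $\cN$ one has $F\ge d^2/C$ by \cite[Lemma 2.4]{WWZ}. So on $\cN$ the Hessian of $F$ is nonnegative, and it is positive definite on the normal space. Taylor expansion at the nearest point of $\cN$ gives (ii), and gives (i) near $\cN$. Elsewhere (i) holds because $F$ is a positive polynomial with leading term $\frac c4|Q|^4$. Part (iii) expresses the rotation invariance of $F$.
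\end{proof}

We will twice use a standard inequality. Let $0\le m\in L^1(B_R)$ satisfy $\int_{B_\rho(x)\cap B_R}m\le M\rho^{1+\alpha}$ for all $x$ and $\rho$, where $\alpha>0$. Then
\begin{equation}\label{trace}
\int m|\zeta|^2\le C_\alpha MR^\alpha\int|\na\zeta|^2\qquad\text{for }\zeta\in H^1_0(B_R).
\end{equation}
Indeed, the Newtonian potential $P$ of $m$ is at most $C_\alpha MR^\alpha$, and $\int|\zeta|^2(-\Delta P)/P\le\int|\na\zeta|^2$.

\subsection{Time slices and energy inequalities}

For $\kappa\ge0$ define the energy density and the stress by
\[
e=e_\kappa(u)=W(u,\na u)+\kappa F(u),\qquad S_{ij}=e\,\delta_{ij}-\pa_iu\cdot W_{p_j}(u,\na u).
\]
Since the dimension is three,
\begin{equation}\label{trS}
\tr S=W+3\kappa F\ge e,\qquad|S|\le Ce.
\end{equation}

\begin{Definition}
Let $B\subset\R^3$ be a ball. A pair $(u,g)\in H^1(B;\cQ)\times L^2(B;\cQ)$ is \emph{admissible with parameter $\kappa$} if the following hold.
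\begin{enumerate}
\item[(A1)] $\dv W_p(u,\na u)-W_Q(u,\na u)-\kappa\cJ(u)=g$ in distributions.
\item[(A2)] $\pa_jS_{ij}=-g\cdot\pa_iu$ in distributions.
\item[(A3)] For each $\sigma>0$ there is $\ell>0$ such that
\[
\int_{B_r(x)}W(u,\na u)\le\int_{B_r(x)}W(u+\zeta,\na u+\na\zeta)+(g+\kappa\cJ(u))\cdot\zeta+\sigma|\na\zeta|^2
\]
whenever $B_r(x)\subset B$, $r\le\ell$, $\zeta\in H^1_0(B_r(x))$ and $\int|\na\zeta|^2\le r$.
\end{enumerate}
\end{Definition}

The length $\ell$ may depend on the pair, and the estimate of Proposition \ref{prop:key} will not depend on it. If $(u,g)$ is admissible with parameter $\kappa$, then $(u(x+r\,\cdot),r^2g(x+r\,\cdot))$ is admissible with parameter $\kappa r^2$. Also $(u,g+\kappa\cJ(u))$ is admissible with parameter $0$, because $\cJ(u)\in L^2$ and $\na F(u)=\cJ(u)\cdot\na u$. The scale-invariant quantities are
\[
\Theta(x,r)=\frac1r\int_{B_r(x)}e,\qquad G(x,r)=r\int_{B_r(x)}|g|^2,\qquad\Psi=\Theta+G.
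\]

\begin{Lemma}\label{lem:discrete}
Let $u$ be a discrete flow and $\kappa=\ep^{-2}$. For each $t>0$ the pair $(u(t),g(t))$ is admissible in every ball $B$. Moreover, for $0\le s<t$,
\begin{gather}
E_\ep(u(t))+\frac12\int_0^t\!\int_{\R^3}|g|^2\le E_\ep(u^0),\label{energy}\\
\|u(t)-u(s)\|_{L^2(B)}\le(t-s+h)^{1/2}\|g\|_{L^2(B\times(s,t+h))}.\label{equi}
\end{gather}
\end{Lemma}

\begin{proof}
Comparing $u^j$ with $u^{j-1}$ in \eqref{scheme} and summing gives \eqref{energy}. The Cauchy--Schwarz inequality gives \eqref{equi}. The variations $u^j+s\xi$ and $u^j(x+sX(x))$, with $\xi,X\in C_c^\infty$, give (A1) and (A2).

Comparing $u^j$ with $u^j+\zeta$ gives the inequality in (A3), with its last term replaced by
\[
\int\frac{|\zeta|^2}{2h}+\kappa\big(F(u^j+\zeta)-F(u^j)-\cJ(u^j)\cdot\zeta\big)\le C_{h,\kappa}\big\|1+|u^j|^2+|\zeta|^2\big\|_{L^3(B)}\|\zeta\|_{L^3}^2.
\]
By Sobolev's inequality this is at most $C'r\int|\na\zeta|^2$, where $C'$ depends on $h,\kappa,u^j,B$. This proves (A3).
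\end{proof}

For a discrete flow, $z_0=(x_0,t_0)$ and $r^2<t_0$, set
\begin{equation}\label{Phi}
\Phi(z_0,r)=r^{-3}\int_{t_0-r^2}^{t_0+r^2}\!\int_{\R^3}\psi\,e_\kappa(u)\,dxdt,\qquad\psi(x)=\exp(-|x-x_0|/r).
\end{equation}

\begin{Lemma}[Local energy inequality]\label{lem:local}
There is $h_0>0$ such that, if $h\le\ep^2$ and $h\le h_0r^2$, then
\[
\sup_{|t-t_0|\le\frac23r^2}\frac1r\int\psi\,e_\kappa(u(t))+\frac1r\int_{|t-t_0|\le\frac23r^2}\int\psi|g|^2\le C\Phi(z_0,r).
\]
\end{Lemma}

\begin{proof}
Scale so that $r=1$ and $x_0=0$. Let $\beta=Mh$, where $M$ is a large constant and $h\le M^{-2}$. Then $\beta\le1$ and $\kappa\le h^{-1}\le\beta^{-2}$. For $\rho>0$ take a cutoff $\varphi$ equal to $1$ in $B_\rho$ and to $0$ outside $B_{\rho+\beta}$, with $|\na\varphi|\le1/\beta$. Use $u^j+\varphi(u^{j-1}-u^j)$ as a competitor in \eqref{scheme}. Since $D^2F\ge-C$, we obtain
\[
\int_{B_\rho}e(u^j)+\frac h2|g^j|^2\le\int_{B_\rho}e(u^{j-1})+C\int_{B_{\rho+\beta}\setminus B_\rho}e(u^j)+e(u^{j-1})+\frac{h^2}{\beta^2}|g^j|^2.
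\]
Multiply by $\exp(-\rho)$ and integrate over $\rho>0$. With $y_j=\int\psi\,e(u^j)$, this gives
\[
y_j+\frac h2\int\psi|g^j|^2\le y_{j-1}+CMh(y_j+y_{j-1})+\frac{Ch}M\int\psi|g^j|^2.
\]
Fix $M\ge4C$ and absorb the last term. There is $t_1\in(t_0-1,t_0-\frac56)$ with $\int\psi\,e(u(t_1))\le6\Phi(z_0,1)$. For $h_0$ small, the discrete Gronwall inequality started at $t_1$ proves the lemma.
\end{proof}

\subsection{Linearization and two regularity criteria}

\begin{Lemma}\label{lem:lin}
Let $U\subset\R^3$ be open and connected. Let $(u_k,g_k)$ satisfy {\rm(A1)} near each compact subset of $U$ for large $k$, with either $\kappa_k\equiv0$ or $\kappa_k\to\infty$. Write $e_k=e_{\kappa_k}(u_k)$. Suppose that $\delta_k\to0$ and that $(e_k+|g_k|^2)/\delta_k$ is bounded in $L^1_{loc}(U)$. Then, along a subsequence, there are constants $q_k\in\cQ$ such that
\[
v_k=\frac{u_k-q_k}{\sqrt{\delta_k}}\wk v\ \text{ in }H^1_{loc},\qquad\frac{g_k}{\sqrt{\delta_k}}\wk\gamma\ \text{ in }L^2_{loc},\qquad A(q_k)\to\bar A.
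\]
Moreover there is a subspace $T\subset\cQ$, with orthogonal projection $\Pi_T$, such that
\begin{equation}\label{linear}
\pa_iv\in T,\qquad\Pi_T\big(\dv(\bar A\na v)-\gamma\big)=0.
\end{equation}
If $\kappa_k\equiv0$, then $T=\cQ$.
\end{Lemma}

\begin{proof}
Let $q_k$ be the mean of $u_k$ on a fixed ball. The convergences follow from Poincar\'e's inequality and the boundedness of $A$. Also $A(u_k)\to\bar A$ locally in measure, and $W_Q(u_k,\na u_k)/\sqrt{\delta_k}\to0$ in $L^1_{loc}$. If $\kappa_k\equiv0$, divide (A1) by $\sqrt{\delta_k}$ and pass to the limit.

Let $\kappa_k\to\infty$. Then $d(u_k)/\sqrt{\delta_k}\to0$ in $L^2_{loc}$, so we may assume $q_k\to q\in\cN$. Put $T=T_q\cN$. Let $H$ be a smooth compactly supported map that equals $Q-\pi(Q)$ near $\cN$, where $\pi$ is the nearest point projection. Then $H(u_k)/\sqrt{\delta_k}\to0$ in $L^2_{loc}$, and its gradient converges weakly to $(I-\Pi_T)\na v$. Hence $\pa_iv\in T$.

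Next let $Y(Q)=\chi(Q)[\Omega,Q]$, where $\Omega\in so(3)$ and $\chi$ is a cutoff equal to $1$ near $\cN$. Test (A1) with $\varphi Y(u_k)$, where $\varphi\in C^\infty_c(U)$. The term with $\cJ$ vanishes by Lemma \ref{lem:F}(iii). The test functions are uniformly bounded and converge to $\varphi[\Omega,q]$ in $H^1$. Dividing by $\sqrt{\delta_k}$ and passing to the limit gives \eqref{linear}.
\end{proof}

\begin{Lemma}\label{lem:small}
There are $\sigma_*,\eta_*>0$ with the following property. Let $(u,g)$ be admissible in $B_1$ with $\kappa=0$, and let the inequality in {\rm(A3)} hold with $\sigma=\sigma_*$ and $\ell=1$. If $\Psi(0,1)\le\eta_*$, then $u\in H^2_{loc}(B_{1/2})$ and
\begin{equation}\label{morrey}
\Psi(x,r)\le Cr^{1/2}\Psi(0,1)\qquad\text{for }|x|\le\tfrac12,\ r\le\tfrac12.
\end{equation}
\end{Lemma}

\begin{proof}
We claim that $\Psi(0,\theta)\le\theta^{1/2}\Psi(0,1)$ for a suitable $\theta\in(0,\frac12)$, if $\sigma_*$ and $\eta_*$ are small. Otherwise there are counterexamples with $\sigma_k\to0$ and $\delta_k=\Psi_k(0,1)\to0$. By Lemma \ref{lem:lin}, $\dv(\bar A\na v)=\gamma$. The interior $H^2$ estimate gives $\|\na v\|_{L^6(B_{1/2})}\le C$.

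Let $\nu$ be a weak limit of the measures $|\na(v_k-v)|^2dx$. Take $s<t<1$ with $\nu(\pa B_t)=0$, and a cutoff $\varphi\in C_c^\infty(B_t)$ equal to $1$ on $B_s$. Use $\zeta_k=\sqrt{\delta_k}\,\varphi(v-v_k)$ in (A3). Both $A(u_k)$ and $A(u_k+\zeta_k)$ tend to $\bar A$ in measure, and
\[
\na(u_k+\zeta_k)/\sqrt{\delta_k}=\na v+(1-\varphi)\na(v_k-v)+o(1)\quad\text{in }L^2(B_t).
\]
Divide (A3) by $\delta_k$ and expand both sides around $\na v$. The cross terms and the terms with $g_k$ and $\sigma_k$ tend to zero. We find $\nu(B_t)\le C\nu(\overline B_t\setminus B_s)$, and letting $s\uparrow t$ gives $\nu(B_t)=0$. So $v_k\to v$ in $H^1_{loc}$, and $\limsup\Psi_k(0,\theta)/\delta_k\le C\theta$. This is a contradiction if $C\theta<\theta^{1/2}$. Iterating the claim from the balls $B_{1/2}(x)$, with a smaller $\eta_*$, proves \eqref{morrey}.

In particular $u$ is H\"older continuous in $B_{1/2}$. Let $w=D_\tau u$ be a difference quotient with small increment $\tau$, and let $\varphi\in C_c^\infty(B_{1/2})$. Testing (A1) with $D_{-\tau}(\varphi^2w)$ and using Young's inequality gives
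\[
\int\varphi^2|\na w|^2\le C\int\big(|\na u|^2+|\na u(\cdot+\tau)|^2\big)|\varphi w|^2+C_\varphi\int_{B_1}|\na u|^2+|g|^2.
\]
By \eqref{morrey} and \eqref{trace}, the first term on the right is at most $C\eta_*\int|\na(\varphi w)|^2$. For $\eta_*$ small we obtain a bound independent of $\tau$.
\end{proof}

\begin{Lemma}\label{lem:H2}
There is $\bar\eta>0$ with the following property. Let $(u,g)$ be admissible in $B_1$, with $u\in H^2_{loc}(B_1)$ and $r^{-1}\int_{B_r(x)}|\na u|^2\le\bar\eta$ for all $B_r(x)\subset B_1$. If $\kappa>0$, assume also $d(u)\le d_0$. Then
\[
\int_{B_{1/2}}|\na^2u|^2+\kappa^2F(u)\le CK,\qquad K=\int_{B_1}|\na u|^2+|g|^2.
\]
\end{Lemma}

\begin{proof}
By (A1) and Lemma \ref{lem:F}(ii),
\begin{equation}\label{normal}
\kappa\,d(u)\le C(|\na^2u|+|\na u|^2+|g|).
\end{equation}
Multiply (A1) by $\pa_l(\varphi^2\pa_lu)$, where $\varphi$ is a cutoff, and integrate by parts in the first and third terms. The bulk energy contributes
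\[
-\kappa\int\varphi^2D^2F(u)[\pa_lu,\pa_lu]\le C\int\varphi^2\kappa\,d(u)|\na u|^2
\]
to the right side. Ellipticity, \eqref{normal} and Young's inequality therefore give
\begin{equation}\label{cacc}
\int\varphi^2\big(|\na^2u|^2+\kappa^2F(u)\big)\le C\int\varphi^2(|\na u|^4+|g|^2)+|\na\varphi|^2|\na u|^2.
\end{equation}

We estimate the quartic term by Hedberg's argument. Let $\frac12\le s<t\le\frac34$. Let $M_1$ and $M_2$ be the maximal functions of $1_{B_t}|\na u|$ and $1_{B_t}|\na^2u|$. For a.e.\ $x\in B_s$ and all $r\le t-s$,
\[
|\na u(x)|\le CrM_2(x)+\min\{M_1(x),C\sqrt{\bar\eta}/r\}.
\]
The choice $r=\min\{t-s,(\sqrt{\bar\eta}/M_2(x))^{1/2}\}$ gives $|\na u|^2\le C\sqrt{\bar\eta}\,(M_2+M_1/(t-s))$. Hence
\[
\int_{B_s}|\na u|^4\le C\bar\eta\int_{B_t}|\na^2u|^2+C(t-s)^{-2}K.
\]
Put $f(s)=\int_{B_s}|\na^2u|^2+\kappa^2F(u)$. Using \eqref{cacc} with an intermediate radius, we get $f(s)\le C\bar\eta f(t)+C(t-s)^{-2}K$. If $C\bar\eta\le\frac12$, the usual iteration \cite[Ch.~V, Lemma 3.1]{Gi} gives $f(\frac12)\le CK$.
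\end{proof}

\subsection{The small-energy estimate}

Lemma \ref{lem:H2} needs small energy at every scale. We now show that one scale suffices.

\begin{Proposition}\label{prop:key}
There is $\eta_1>0$ with the following property. If $(u,g)$ is admissible in $B_1$ with $\kappa=0$ or $\kappa\ge4$, and $\Psi(0,1)\le\eta_1$, then $u\in H^2(B_{1/4})$ and
\[
\int_{B_{1/4}}|\na^2u|^2+\kappa^2F(u)\le C\Psi(0,1).
\]
\end{Proposition}

\begin{proof}
The proof is carried out twice, first for $\kappa=0$ and then for $\kappa\ge4$. Only Step 1 differs in the two cases.

\medskip\noindent\emph{Step 1. The base scale and bad balls.}
If $\kappa=0$, let $\ell\le\frac12$ be a length for which (A3) holds with $\sigma=\sigma_*$. If $\kappa\ge4$, let $\ell=\kappa^{-1/2}$. Whenever we rescale a pair, we rescale $\ell$ as a length. We claim that if $B_\ell(x)$ lies in the domain and $\Psi(x,\ell)$ is below a fixed constant, then $u$ is of class $H^2$ near $x$ and
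\begin{equation}\label{base}
\sup_{s\le\ell}\frac1s\int_{B_s(x)}|\na u|^2\le C\Psi(x,\ell),\qquad d(u(x))^2\le C\Psi(x,\ell)\ \text{ if }\kappa>0.
\end{equation}
For $\kappa=0$ this is Lemma \ref{lem:small}. For $\kappa>0$, rescale so that $x=0$ and $\ell=\kappa=1$. Lemma \ref{lem:F}(i) gives $\|d(u)\|^2_{H^1(B_1)}\le C\Psi(0,1)$, and then $\|\cJ(u)\|_{L^2(B_1)}^2\le C\Psi(0,1)$. The proposition with parameter $0$, applied to $(u,g+\cJ(u))$, gives $\|\na u\|^2_{H^1(B_{1/4})}\le C\Psi(0,1)$. Now \eqref{base} follows from the embeddings $H^1\subset L^6$ and $W^{1,6}\subset L^\infty$.

Fix a small constant $\eta_0$. Call a ball $B_s(y)$ in the domain \emph{bad} if $s\ge\ell$ and $\Theta(y,s)\ge\eta_0$. Suppose that $B_{2r}(x)$ lies in the domain, that $\ell\le r$ and $G(x,2r)\le\eta_0$, and that no bad ball of radius at most $r$ has its centre in $B_r(x)$. For $\eta_0$ small enough, \eqref{base} shows that Lemma \ref{lem:H2} applies in $B_r(x)$. Thus
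\begin{equation}\label{nobad}
r\int_{B_{r/2}(x)}|\na^2u|^2+\kappa^2F(u)\le C\Psi(x,r).
\end{equation}
It remains to prove that, if $\Psi(0,1)$ is small enough, no bad ball has its centre in $B_{1/2}$.

\medskip\noindent\emph{Step 2. Limits of bad balls.}
Consider a sequence of admissible pairs as in Lemma \ref{lem:lin}, such that
\[
\ell_k\to0,\qquad|g_k|^2/\delta_k\to0\ \text{ in }L^1_{loc}(U),\qquad\mu_k:=2\delta_k^{-1}e_k\,dx\wk\mu\ \text{ in }U.
\]
Let $Z$ be the set of $x\in U$ for which, along some subsequence, there are bad balls with centres tending to $x$ and radii tending to $0$. This set is relatively closed in $U$. Assume that
\begin{equation}\label{density}
\liminf_{\rho\to0}\frac{\mu(\overline B_\rho(x))}{2\rho}\ge1\qquad\text{for all }x\in Z.
\end{equation}
We prove three facts.
\begin{enumerate}
\item[(a)] $\mu(E)\ge\int_\R\#(Z\cap E\cap f^{-1}(t))\,dt$ for every Borel set $E\subset U$ and every $1$-Lipschitz function $f$.
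\item[(b)] $Z$ is the support of the singular part of $\mu$. In particular, passing to a subsequence does not change $Z$.
\item[(c)] Let $O\subset U$ be open, and suppose that $Z\cap O$ is nonempty and has compact closure $Y\subset U$. Then $Y\setminus O$ contains at least two points.
\end{enumerate}
By \cite[Theorem 2.56]{AFP}, \eqref{density} implies $\mu(E)\ge\cH^1(Z\cap E)$. By \cite[2.10.11]{Fe}, $\cH^1(Z\cap E)$ is at least the integral in (a). This proves (a), and shows that $Z$ is Lebesgue null.

Apply Lemma \ref{lem:lin}. Here $\gamma=0$, so $v$ is smooth in all of $U$. By \eqref{linear}, its stress $\bar S_{ij}=\frac12\bar A[\na v,\na v]\delta_{ij}-\pa_iv\cdot(\bar A\na v)_j$ satisfies
\[
\pa_j\bar S_{ij}=-\pa_iv\cdot\dv(\bar A\na v)=0.
\]
Bad balls inside a fixed compact subset of $U$ have radius $O(\delta_k)$. Hence a closed ball in $U\setminus Z$ contains no bad ball for large $k$. By \eqref{nobad}, $v_k\to v$ in $H^1_{loc}(U\setminus Z)$ and $\kappa_kF(u_k)/\delta_k\to0$ in $L^1_{loc}(U\setminus Z)$. Therefore, along a subsequence,
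\[
\mu=\bar A[\na v,\na v]\,dx+\nu,\qquad2\delta_k^{-1}S_k\,dx\wk2\bar S\,dx+\mathsf M,
\]
where the measure $\nu$ and the matrix-valued measure $\mathsf M$ are carried by $Z$. Together with \eqref{density}, this proves (b). In (A2) we have $|g_k||\na u_k|/\delta_k\to0$ in $L^1_{loc}$. Using also \eqref{trS}, we obtain
\begin{equation}\label{defect}
\pa_j\mathsf M_{ij}=0,\qquad\tr\mathsf M\ge\nu,\qquad|\mathsf M|\le C\nu.
\end{equation}

Suppose that (c) fails. Then $Y\setminus O\subset\{p\}$ for some $p\notin Z\cap O$. For $\rho>0$ choose $\chi\in C_c^\infty(O)$ equal to $1$ near the compact set $Y\setminus B_\rho(p)$. Choose a cutoff $\varphi$ equal to $0$ in $B_{2\rho}(p)$ and to $1$ outside $B_{3\rho}(p)$, with $|\na\varphi|\le2/\rho$. On $Z\cap O$, the vector field $\chi\varphi\,(x-p)$ has gradient $\varphi I+(x-p)\otimes\na\varphi$. Testing \eqref{defect} with this field gives
\[
\nu(O\setminus B_{3\rho}(p))\le C\nu(O\cap B_{3\rho}(p)).
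\]
The right side tends to $0$ with $\rho$. Thus $\nu(O)=0$, contrary to (b).

\medskip\noindent\emph{Step 3. The ball of least scaled energy.}
Suppose that there is a sequence of pairs with $\tau=\Psi(0,1)\to0$, each having a bad ball centred in $B_{1/2}$. This ball has radius at most $\tau/\eta_0$. For each pair, minimize
\[
\Theta(y,r)+\frac{\sqrt\tau\,r}{1-|y|}
\]
over the compact set of $(y,s,r)$ with $\ell\le s\le r\le1-|y|$ and $\Theta(y,s)\ge\eta_0$. Let the minimum $\delta>0$ be attained at $(y,s,r)$. The given bad ball, with $r=\tau^{1/4}$, shows that $\delta\le3\tau^{3/4}$. Hence $r\le(1-|y|)/2$ for small $\tau$, and $G(y,2r)\le2r\tau\le2\sqrt\tau\,\delta$.

Let $B_{s'}(y')$ be bad, with $|y'-y|\le r$ and $s'\le\rho r\le r$. Then $1-|y'|\ge(1-|y|)/2\ge r$, so minimality gives $\Theta(y',\rho r)\ge(1-2\rho)\delta$.

Rescale $B_r(y)$ to $B_1$. We obtain admissible pairs in $B_2$ with $\delta_k\to0$ and $\int_{B_2}|g_k|^2=o(\delta_k)$. They satisfy $\mu_k(B_1)\le2$ and
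\begin{equation}\label{lower}
\mu_k(B_\rho(y))\ge2\rho(1-2\rho)\qquad\text{if $B_s(y)$ is bad, }|y|\le1,\ s\le\rho\le1.
\end{equation}
Every bad ball in $B_1$ has radius at most $\delta_k/\eta_0$, and there is one centred at $0$. In particular $\ell_k\to0$, so $\kappa_k\to\infty$ in the case $\kappa>0$. By \eqref{lower}, Step 2 applies to a subsequence with $U=B_1$, and $0\in Z$.

By (c), $Z$ meets every sphere $\pa B_\rho$, $0<\rho<1$, in at least two points. By (a), the image of $\mu$ under $x\mapsto|x|$ is at least $2\,d\rho$ on $(0,1)$. Since $\mu(B_1)\le2$, it equals $2\,d\rho$, and almost every sphere contains exactly two points of $Z$.

\medskip\noindent\emph{Step 4. Isolating one strand.}
Fix $R\in(0,1)$ with $Z\cap\pa B_R=\{p_1,p_2\}$. By (c) with $O=B_R$, both points lie in the closure of $Z\cap B_R$. Let $K_1\ni p_1$ and $K_2\ni p_2$ be open circular cones with vertex $0$ whose closures meet only at $0$. For small $\beta>0$, the shell $D=\{R-3\beta\le|x|\le R+\beta\}$ lies in $B_1\setminus\{0\}$, and $Z\cap D\subset K_1\cup K_2$. As $\mu(D)=8\beta$, we may assume $\mu(D\cap\overline K_1)\le4\beta$.

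We use the rising sun argument. Let $R_k$ maximize $\mu_k(D\cap K_1\cap B_\rho)-\frac32\rho$ over $\rho\in[R-3\beta,R+\beta]$. Then
\begin{equation}\label{sun}
\mu_k\big(K_1\cap\{R_k<|x|<\rho\}\big)\le\tfrac32(\rho-R_k)\qquad\text{for }R_k\le\rho\le R+\beta.
\end{equation}
Comparison with $\rho=R-3\beta$ gives $\frac32(R_k-R+3\beta)\le4\beta+o(1)$, that is, $R_k\le R-\beta/3+o(1)$. So the set
\[
V_k=K_1\cap\{R_k<|x|<R+\beta\}
\]
contains a fixed neighbourhood of $p_1$. Along a subsequence it contains bad balls whose centres tend to $p_1$.

The bad balls contained in $V_k$ form a compact family, since their radii are at least $\ell_k$. Choose one, $B_{s_k}(y_k)$, with $|y_k|$ least, and put $r_k=|y_k|-R_k\ge s_k$. We may assume $y_k\to y$ and $R_k\to R_\infty$. Then $|y|\le R$ and $y\in Z\cap D\cap\overline K_1\subset K_1$.

We claim that $r_k\to0$. Otherwise $R_\infty<|y|$. By the choice of $y_k$, the set $Z$ does not meet $K_1\cap\{R_\infty<|x|<|y|\}$. Let $O=K_1\cap\{R_\infty<|x|<R\}$. Then $Z\cap O$ is nonempty, and $p_1$ is the only point of its closure outside $O$. This contradicts (c).

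\medskip\noindent\emph{Step 5. The second blow-up.}
By \eqref{sun},
\[
\eta_0s_k\le\tfrac12\delta_k\,\mu_k(B_{s_k}(y_k))\le\tfrac32\delta_kr_k.
\]
Hence $\ell_k/r_k\le s_k/r_k\to0$. Rescale $B_{r_k}(y_k)$ to $B_1$, keeping the same $\delta_k$. The new measures are $\mu_k'(E)=r_k^{-1}\mu_k(y_k+r_kE)$.

Let $\omega=y/|y|$ and $U'=\{x\cdot\omega>-1\}$. We have $|y_k+r_kx|=R_k+r_k(1+x\cdot\omega+o(1))$ locally uniformly in $x$. Since $y\in K_1$, each compact subset of $U'$ lies in the rescaled $V_k$ for large $k$. By \eqref{sun}, a subsequence of $\mu_k'$ converges in $U'$ to a measure $\mu'$ with
\begin{equation}\label{slab}
\mu'(\{-1<x\cdot\omega<t\})\le\tfrac32(t+1)\qquad\text{for all }t>0.
\end{equation}
The rescaling only decreases $\int|g_k|^2$, and \eqref{lower} gives $\mu'(\overline B_\rho(x))\ge2\rho$ whenever $x$ lies in the new limit set $Z'$ and $\overline B_\rho(x)\subset U'$. So Step 2 applies in $U'$.

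We have $0\in Z'$, and the choice of $y_k$ implies $Z'\subset\{x\cdot\omega\ge0\}$. Each $x\in Z'$ has $\mu'(\overline B_{1/2}(x))\ge1$, so \eqref{slab} shows that $Z'\cap\{x\cdot\omega\le t\}$ is compact. By (c) with $O=\{-1<x\cdot\omega<t\}$, every plane $\{x\cdot\omega=t\}$ with $t>0$ contains at least two points of $Z'$. Now (a) and \eqref{slab} give
\[
2t\le\tfrac32(t+1)\qquad\text{for all }t>0,
\]
which is false for $t>3$. This contradiction proves the proposition.
\end{proof}

\subsection{Compactness of slices and parabolic decay}

\begin{Lemma}\label{lem:compact}
Let $(u_k,g_k)$ be admissible in $B_2$, with $\kappa_k\equiv0$ or $\kappa_k\to\infty$. Suppose that $\int_{B_2}e_k+|g_k|^2$ is bounded, $u_k\wk u$ in $H^1$ and $g_k\wk g$ in $L^2$. Then
\begin{equation}\label{slice}
\int W_p(u,\na u)\cdot\na\xi+\big(W_Q(u,\na u)+g\big)\cdot\xi=0.
\end{equation}
If $\kappa_k\equiv0$, this holds for all $\xi\in C_c^\infty(B_1;\cQ)$. If $\kappa_k\to\infty$, then $u\in\cN$ a.e., and it holds for all $\xi=[\Omega,u]$ with $\Omega\in C_c^\infty(B_1;so(3))$.
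\end{Lemma}

\begin{proof}
Here $C$ may depend on the sequence and the test function. Pass to a subsequence with $(e_k+|g_k|^2)dx\wk m$, and put
\[
X=\{x\in\overline B_1:m(\overline B_r(x))\ge\eta_1r\ \text{ for all }0<r<\tfrac12\}.
\]
This set is compact and can be covered by $C/r$ balls of radius $r$. So its $2r$-neighbourhood $X_{2r}$ has volume at most $Cr^2$. Near any other point of $\overline B_1$, Proposition \ref{prop:key} bounds $u_k$ in $H^2$. There $u_k\to u$ uniformly and in $H^1$.

Let $\chi_r$ be a Lipschitz cutoff equal to $0$ on $X_r$ and to $1$ outside $X_{2r}$, with $|\na\chi_r|\le1/r$. Test (A1) with $\chi_r\xi$ in the first case and with $\chi_r[\Omega,u_k]$ in the second. In the second case the term with $\cJ$ vanishes by Lemma \ref{lem:F}(iii). Letting $k\to\infty$ gives \eqref{slice} for $\chi_r\xi$. Finally, $\xi$ is bounded, $\chi_r\to1$ a.e., and
\[
\int|\na u||\na\chi_r|\le C\|\na u\|_{L^2(X_{2r})}\to0\qquad\text{as }r\to0.\qedhere
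\]
\end{proof}

\begin{Remark}
A solution of (A1) with $g=0$ that is smooth on a closed ball is admissible. Indeed (A2) follows by differentiation, and (A3) follows from Taylor's formula and Poincar\'e's inequality. Thus weak limits of smooth critical points of $E_\ep$ with bounded energy solve the static form of \eqref{limit}. When $L_4=0$ all critical points are smooth in the interior, so in that case this answers the question of \cite{FH} mentioned in the introduction.
\end{Remark}

We pass from slices to space-time by the following observation.

\smallskip\noindent
(GT) \emph{Let $b_k\ge0$ be bounded in $L^1(I)$, where $I$ is a bounded interval, and let $f_k$ be measurable. Suppose that, for a.e.\ $t$, $f_k(t)\to0$ along every subsequence on which $b_k(t)$ is bounded. Then $f_k\to0$ in measure.}

\smallskip\noindent
Indeed, $f_k1_{\{b_k\le M\}}\to0$ a.e.\ for each $M$, and $|\{b_k>M\}|\le C/M$.

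\begin{Lemma}\label{lem:decay}
There are $\theta\in(0,\frac14)$ and $\eta_2>0$ with the following property. If a discrete flow has $h\le\ep^2$, $\ep\le\eta_2r$ and $\Phi(z_0,r)\le\eta_2$, then $\Phi(z_0,\theta r)\le\theta^{3/2}\Phi(z_0,r)$.
\end{Lemma}

\begin{proof}
Suppose that no $\eta_2$ works for a given $\theta$. After translating and scaling, we have counterexamples with $z_0=0$, $r=1$, $\kappa_k\to\infty$, $h_k\to0$ and $\delta_k=\Phi_k(0,1)\to0$. Let $I=(-\frac12,\frac12)$, let $q_k$ be the mean of $u_k(0)$ on $B_1$, and put $v_k=(u_k-q_k)/\sqrt{\delta_k}$.

By Lemma \ref{lem:local}, $\delta_k^{-1}\int_{B_1}e_k(t)$ is bounded uniformly for $t\in I$, and $b_k(t)=\delta_k^{-1}\int_{B_1}|g_k(t)|^2$ is bounded in $L^1(-\frac23,\frac23)$. By \eqref{equi} and the Arzel\`a--Ascoli argument, along a subsequence $v_k(t)\wk v(t)$ in $H^1(B_1)$ for every $t\in I$. Also $g_k/\sqrt{\delta_k}\wk\pa_tv$ in $L^2(B_1\times I)$, and $q_k\to q\in\cN$. The proof of Lemma \ref{lem:lin}, with test functions depending also on $t$, gives \eqref{linear} with $\gamma=\pa_tv$. So $\Pi_Tv$ solves a uniformly parabolic system with constant coefficients, and $|\na v|\le C$ on $B_{1/4}\times(-\frac14,\frac14)$.

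Put
\[
f_k(t)=\int_{B_{1/4}}|\na v_k(t)-\na v(t)|^2+\delta_k^{-1}\kappa_kF(u_k(t)).
\]
By Proposition \ref{prop:key}, $f_k(t)\to0$ along every subsequence on which $b_k(t)$ is bounded. The $f_k$ are uniformly bounded, so (GT) gives $\int_If_k\to0$. Splitting the integral \eqref{Phi} at $|x|=\frac14$, we find
\[
\limsup_k\frac{\Phi_k(0,\theta)}{\delta_k}\le C\theta^2+\theta^{-3}\exp\Big(-\frac{1-\theta}{4\theta}\Big).
\]
For small $\theta$ this is less than $\theta^{3/2}$, a contradiction.
\end{proof}

\section{Proof of the main theorem and the equation of the director}

\subsection{The relaxed and the limit Q-tensor equations}

Consider discrete flows $u_k$ with initial energies at most $E_0$ and $h_k\to0$, where either $\ep$ is fixed or $\ep_k\to0$. By \eqref{energy} and Lemma \ref{lem:F}(i), the $u_k(t)$ are uniformly bounded in $H^1_{loc}$. By \eqref{equi}, a subsequence converges to some $u$ in $L^2_{loc}(\R^3)$, locally uniformly in $t\ge0$. Then
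\begin{equation}\label{conv}
u_k(t)\wk u(t)\ \text{ in }H^1_{loc}\text{ for every }t\ge0,\qquad g_k\wk\pa_tu\ \text{ in }L^2(\R^3\times\R_+).
\end{equation}
The energy bound passes to $u$ by lower semicontinuity. If $\ep_k\to0$, then $u\in\cN$ a.e.

We identify the equation of $u$. Suppose first that $\ep_k\to0$. Let $\xi=[\Omega,u]$ with $\Omega\in C_c^\infty(\R^3\times\R_+;so(3))$, and put
\[
f_k(t)=\int_{\R^3}g_k\cdot\xi+W_p(u,\na u)\cdot\na\xi+W_Q(u,\na u)\cdot\xi,\qquad b_k(t)=\int_{\R^3}|g_k|^2.
\]
Fix $t$. Any subsequence on which $b_k(t)$ is bounded has a further subsequence on which $g_k(t)$ converges weakly. Along the latter, $f_k(t)\to0$ by Lemma \ref{lem:compact}, rescaled to a large ball. By (GT), $f_k\to0$ in measure. As $f_k$ is bounded in $L^2(\R_+)$ and has fixed compact support, $\int f_k\,dt\to0$. With \eqref{conv}, this is \eqref{weak} for $u$ and this $\xi$.

A general tangent field $\xi$ equals $[\Omega,u]$ with $\Omega=s_+^{-2}[\xi,u]$. Mollifications of this $\Omega$ converge in $L^2_tH^1_x$ and boundedly a.e. So $u$ is a weak solution of \eqref{limit}.

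\begin{proof}[Proof of Proposition \ref{prop:exist}]
For fixed $\ep$, the compactness above gives a variational solution $u$ and the stated bounds. The pairs $(u_k(t),g_k(t)+\kappa\cJ(u_k(t)))$ are admissible with parameter $0$, and $\cJ(u_k(t))\wk\cJ(u(t))$ in $L^2_{loc}$. Repeat the preceding argument with $\xi\in C_c^\infty(\R^3\times\R_+;\cQ)$, adding $\int\kappa\cJ(u)\cdot\xi$ to $f_k$. The first case of Lemma \ref{lem:compact} then gives \eqref{flow}.

Let $A$ be constant. For a solution with the stated bounds, $d(Q_\ep)\in L^\infty_tH^1_x$, so $\cJ(Q_\ep)\in L^\infty_tL^2_x$. Elliptic regularity gives $\na^2Q_\ep\in L^2(\R^3\times(0,T))$ for every $T$. The difference $w$ of two such solutions lies in $H^1(\R^3\times(0,T))$. Since $D^2F\ge-C$, it satisfies $\frac d{dt}\|w\|_2^2\le C\kappa\|w\|_2^2$. Hence $w=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, part 1]
The nonnegative measures $\mu$ on $\R^3\times\R_+$ with $\mu(\R^3\times I)\le E_0|I|$ for all intervals $I$ form a compact metrizable set for weak convergence. For fixed $k$, the measures $e_{\kappa_k}(u)\,dxdt$ of the discrete flows defining $Q_k$ have a limit point $\mu^k$. By lower semicontinuity, $\mu^k\ge e_{\kappa_k}(Q_k)\,dxdt$.

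Choose one of these discrete flows, $u_k$, such that $h_k\le\ep_k^2$, its energy measure is within distance $1/k$ of $\mu^k$, and
\[
\sup_{t\le k}\|u_k(t)-Q_k(t)\|_{L^2(B_k)}\le1/k.
\]
Along a subsequence, \eqref{conv} holds with a limit $Q$, and $Q_k(t)\wk Q(t)$ for every $t$. We have just shown that $Q$ is a weak solution of \eqref{limit}, and $Q(0)=Q_0$. Passing to a further subsequence, $e_{\kappa_k}(u_k)\,dxdt$ and $\mu^k$ converge to the same measure $\mu$.
\end{proof}

\subsection{Partial regularity}

We prove part 3 with $Q$ in place of $n$. Define $\Phi(z,r)$ by \eqref{Phi}, with $\mu$ in place of $e_\kappa(u)\,dxdt$. Because of the bound $E_0|I|$ on time strips, $\Phi$ is continuous and is the pointwise limit of the corresponding quantities for $u_k$. Set
\[
\Sigma=\{z=(x,t):\Phi(z,r)\ge\eta_2\ \text{ for all }0<r<\sqrt t\}.
\]
This set is relatively closed.

\medskip\noindent\emph{Size of $\Sigma$.}
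Since $\Phi(z,r)\le2E_0/r$, we have $\Sigma_t=\emptyset$ for $t>T_0=(2E_0/\eta_2)^2$. Let $z_1,\dots,z_N\in\Sigma$ be $r$-separated in the parabolic metric, with $t_i>r^2$. Then
\[
\sum_i\exp(-|x-x_i|/r)\,1_{\{|t-t_i|<r^2\}}\le C.
\]
Integrating against $\mu$ gives $Nr^3\le CE_0(T_0+r^2)$. If all the $t_i$ are equal, it gives $Nr^3\le CE_0r^2$. Taking maximal separated sets and letting $r\to0$, we obtain $\cH^1(\Sigma_t)\le CE_0$, and $\mathcal P^3(\Sigma\cap\{t>\tau\})\le CE_0^3$ for every $\tau>0$. Now let $\tau\to0$.

\medskip\noindent\emph{H\"older continuity.}
Let $z_0\notin\Sigma$. There is $r_0$ with $\Phi(z,r_0)<\eta_2$ for all $z$ near $z_0$. Lemma \ref{lem:decay} passes to the limit, and iteration gives $\Phi(z,r)\le Cr^{3/2}$ for these $z$ and all $r\le r_0$. From now on $C$ may depend on $z_0$. Write $P_r(z)=B_r(x)\times(t-r^2,t+r^2)$. By Lemma \ref{lem:local}, for $z=(x,t)$ near $z_0$ and small $r$,
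\begin{equation}\label{finaldecay}
\limsup_k\frac1r\int_{B_r(x)}e_{\kappa_k}(u_k(t))+\frac1r\int_{B_r(x)}|\na Q(t)|^2+\frac1r\iint_{P_r(z)}|\pa_tQ|^2\le Cr^{3/2}.
\end{equation}
Poincar\'e's inequality and Campanato's criterion show that, near $z_0$, $Q$ is H\"older continuous with exponent $\frac34$ in the parabolic metric.

\medskip\noindent\emph{Smoothness.}
Take coordinates $y$ on $\cN$ near $Q(z_0)$ in which the metric tensor at $Q(z_0)$ is the identity. After multiplication by the inverse metric, \eqref{weak} becomes
\[
\pa_ty-\dv(\mathsf B(y)\na y)=f(y,\na y).
\]
Here $\mathsf B$ and $f$ are smooth, $f$ is quadratic in $\na y$, and $\mathsf B$ is positive definite if the chart is small.

Let $w$ solve $\pa_tw=\dv(\mathsf B(y(z))\na w)$ in $P_r(z)$, with $w=y$ on the parabolic boundary. By \eqref{finaldecay}, and by \eqref{trace} at each time,
\[
\iint_{P_r}|\na y|^2|\zeta|\le Cr^{3/4}\|\na y\|_{L^2(P_r)}\|\na\zeta\|_{L^2(P_r)}\qquad\text{for }\zeta\in L^2_tH^1_0(B_r).
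\]
So we may test the difference of the two equations with $y-w$. Since $|\mathsf B(y)-\mathsf B(y(z))|\le Cr^{3/4}$, this gives
\[
\iint_{P_r}|\na(y-w)|^2\le Cr^{3/2}\iint_{P_r}|\na y|^2\le Cr^6.
\]
Let $\phi(r)=\iint_{P_r}|\na y-(\na y)_{P_r}|^2$. The interior estimates for $w$ yield $\phi(\rho)\le C(\rho/r)^7\phi(r)+Cr^6$ for $\rho\le r$. Hence $\phi(\rho)\le C\rho^6$ by \cite[Ch.~III, Lemma 2.1]{Gi}. As $|P_\rho|=C\rho^5$, the gradient $\na y$ is H\"older continuous. Schauder theory for linear parabolic systems now shows that $Q$ is smooth near $z_0$.

\medskip\noindent\emph{Strong convergence.}
Let $K\subset(\R^3\times\R_+)\setminus\Sigma$ be compact, with time slices $K_t$. Fix $t$ and a subsequence on which $\|g_k(t)\|_2$ is bounded. By \eqref{finaldecay}, Proposition \ref{prop:key} applies to $u_k(t)$, for large $k$, in a small ball around each point of $K_t$. So along this subsequence
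\[
\int_{K_t}|\na u_k-\na Q|^2+\kappa_kF(u_k)\to0.
\]
These integrals are uniformly bounded, so by (GT) the integral over $K$ tends to zero. Thus $\mu=W(Q,\na Q)\,dxdt$ outside $\Sigma$.

For $0\le\varphi\in C_c((\R^3\times\R_+)\setminus\Sigma)$ it follows that
\[
\limsup_k\iint\varphi\,e_{\kappa_k}(Q_k)\le\lim_k\int\varphi\,d\mu^k=\iint\varphi\,W(Q,\na Q).
\]
Expand $W(Q_k,\na Q_k)$ around $\na Q$ and use \eqref{H}. The cross term tends to zero, and we get
\[
\iint\varphi\big(|\na Q_k-\na Q|^2+\ep_k^{-2}F(Q_k)\big)\to0.
\]

\subsection{The Oseen--Frank flow}

An $H^1$ map from a ball of any dimension into $\cN\simeq\R P^2$ has an $H^1$ lifting to $S^2$, unique up to sign (see \cite{BC}, and also \cite{BZ}). We apply this on the sets $B_R\times(0,R)$, which are bi-Lipschitz to balls, and match the signs. This gives $n$ with $Q=s_+(n\otimes n-\frac13I)$ and
\[
|\na Q|^2=2s_+^2|\na n|^2,\qquad|\pa_tQ|^2=2s_+^2|\pa_tn|^2.
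\]
Hence $n\in C([0,\infty);L^2_{loc})$, and $n(0)$ is an $H^1_{loc}$ lifting of $Q_0$. Replacing $n$ by $-n$ gives the other lifting. By uniqueness of liftings, $n$ is smooth wherever $Q$ is. This completes part 3.

For $\varphi\in C_c^\infty(\R^3\times\R_+;\R^3)$, put $m=\varphi-(\varphi\cdot n)n$ and $\xi=s_+(m\otimes n+n\otimes m)$. Then $\xi$ is allowed in \eqref{weak}, and $\pa_tQ\cdot\xi=2s_+^2\,\pa_tn\cdot\varphi$. By the chain rule, \eqref{weak} becomes
\[
\iint2s_+^2\,\pa_tn\cdot\varphi+\widehat W_p(n,\na n)\cdot\na m+\widehat W_n(n,\na n)\cdot m=0.
\]
This is the weak form of \eqref{director}. Theorem \ref{thm:main} is proved.\qed

\begin{proof}[Proof of Corollary \ref{cor}]
Take $W$ from (E3) and $Q_{k,0}=s_+(n_0\otimes n_0-\frac13I)$. The last two terms in the identity above are the derivative of the energy along $(n+sm)/|n+sm|$ at $s=0$. So they depend only on the values of $\widehat W$ on unit vector fields. On such fields $\widehat W-W_{OF}$ is a constant multiple of $\tr((\na n)^2)-(\dv n)^2$, whose first variation vanishes. Hence $n(x,2s_+^2t)$ is the required solution.
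\end{proof}

\end{document}
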